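\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{introdefn}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Ch}{Ch}

\title{Sharp Geometric Bounds on the Fastest Mixing Markov Chain}
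\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Olesker-Taylor and Zanetti proved that an $n$-vertex graph with vertex conductance $\psi$ carries a reversible chain, with uniform equilibrium, whose spectral gap is $\gtrsim\psi^2/\log n$ and whose mixing time is $\lesssim\psi^{-2}(\log n)^2$. We determine the true worst-case order of both quantities. For maximum degree at most $d$, they are
\[
\psi^2/\kappa\quad\text{and}\quad\kappa\,\psi^{-2}\log(2\psi n),
\quad\text{where}\quad
\kappa=\min\Bigl\{\log d,\ \frac{\log n}{\log(\psi^{-1}\log n)}\Bigr\},
\]
for all $n,d\ge3$ and all $\psi$ between $1/n$ and a universal constant.

In particular, the gap loses no logarithmic factor when $\psi$ is polynomially small. For vertex expanders the worst-case fastest mixing time has order $(\log n)^2/\log\log n$; the previous lower bound was $(\log n)^{5/4-o(1)}$. The bound on the gap comes from rounding through a Gaussian channel. The slowly mixing graphs are discretised arithmetic quotients of products of hyperbolic planes.
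\end{abstract}

\begin{quote}\small
\emph{Keywords:} mixing time, vertex conductance, fastest mixing Markov chain, Cheeger inequality

\emph{MSC 2020 subject classifications:} 05C48, 05C81, 60J10
\end{quote}

\tableofcontents

\section{Introduction}

\subsection{Set-Up and Motivation}

Suppose that we wish to sample a vertex of a network by running a Markov chain along its edges, and that we are free to choose the transition probabilities. Finding the best choice is the \emph{Fastest Mixing Markov Chain} problem of Boyd, Diaconis and Xiao \cite{BDX04}. Olesker-Taylor and Zanetti \cite{OZ24} showed that, up to logarithmic factors and a square, its solution is governed by the vertex conductance. This paper identifies those logarithmic factors.

All graphs are finite and connected, with at least two vertices. Logarithms are natural, and $\lesssim$, $\gtrsim$ and $\asymp$ suppress universal constants.

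\begin{introdefn}[Optimal Gap and Vertex Conductance]
Let $G=(V,E)$ be a graph and $\pi$ a positive probability measure on $V$. Write $\cM(G,\pi)$ for the set of $\pi$-reversible transition matrices $P$ which have $P(v,v)\ge\frac12$ for all $v$ and otherwise move only along edges. The spectral gap $\gamma_P$ is one minus the second largest eigenvalue of $P$. Set
\[
\gamma^\star_\pi(G):=\max_{P\in\cM(G,\pi)}\gamma_P
\quad\text{and}\quad
\Psi^\star_\pi(G):=\min_{0<\pi(S)\le1/2}\pi(\partial S)/\pi(S),
\]
where $\partial S$ is the set of vertices outside $S$ with a neighbour in $S$. We drop $\pi$ from the notation when it is uniform.
\end{introdefn}

\begin{introdefn}[Mixing Times]
For $P\in\cM(G)$, let $\tau_P$ be the least $t$ such that $\bigl||V|P^t(x,y)-1\bigr|\le\frac14$ for all $x,y$. Let $\tau^\TV_P$ be the least $t$ such that every $P^t(x,\cdot)$ is within $\frac14$ of uniform in total variation.
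\end{introdefn}

The spectral decomposition gives the standard relations
\begin{equation}\label{eq:relax}
\tau_P^\TV\le\tau_P\le\lceil\gamma_P^{-1}\log(4|V|)\rceil .
\end{equation}
The main theorem of \cite{OZ24} is
\[
\Psi^\star(G)^2/\log|V|\lesssim\gamma^\star(G)\lesssim\Psi^\star(G).
\]
It yields a chain with $\tau_P\lesssim\Psi^\star(G)^{-2}(\log|V|)^2$. One logarithm here comes from the gap and the other from \eqref{eq:relax}. We ask how much of each is needed, and whether both can be needed on the same graph.

\subsection{Main Results}

\begin{introdefn}[The Class $\cG$ and the Factor $\kappa$]
Let $n,d\ge3$ be integers and let $\psi\in[1/n,1]$. The class $\cG(n,d,\psi)$ consists of the graphs with at most $n$ vertices, maximum degree at most $d$ and $\Psi^\star(G)\ge\psi$. Set
\[
\kappa=\kappa(n,d,\psi):=\min\Bigl\{\log d,\ \frac{\log n}{\log(\psi^{-1}\log n)}\Bigr\}.
\]
\end{introdefn}

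Both terms in the minimum are at least $\frac12$. Requiring $\psi\ge1/n$ costs nothing, because our graphs are connected.

\subsubsection*{Worst-Case Gap and Mixing Time}

\begin{introthm}[Fast Chains]\label{thm:A}
For every $G\in\cG(n,d,\psi)$ there is $P\in\cM(G)$ with
\[
\gamma_P\gtrsim\psi^2/\kappa
\quad\text{and}\quad
\tau_P\lesssim\kappa\,\psi^{-2}\log(2\psi n).
\]
\end{introthm}

The best earlier bounds in these parameters have $\min\{\log d,\log n/\log\log n\}$ in place of $\kappa$, and $\log n$ in place of $\log(2\psi n)$; see \cite{JPV22,KLT22,Spa26}. The next theorem shows that no further improvement is possible, even if mixing is only required in total variation.

\begin{introthm}[Slow Graphs]\label{thm:B}
There is a universal $\psi_0>0$ such that, for all $n,d\ge3$ and $\psi\in[1/n,\psi_0]$, some $G\in\cG(n,d,\psi)$ satisfies
\[
\gamma_P\lesssim\psi^2/\kappa
\quad\text{and}\quad
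\tau_P^\TV\gtrsim\kappa\,\psi^{-2}\log(2\psi n)
\quad\text{for all }P\in\cM(G).
\]
\end{introthm}

\subsubsection*{General Equilibrium Distributions}

Our bound on the gap holds for any $\pi$. The role of $\log n$ is then played by the entropy $H(\pi):=-\sum_v\pi(v)\log\pi(v)$.

\begin{introthm}[Entropic Cheeger Inequality]\label{thm:C}
Let $\psi\in(0,1]$ and $h>1$. If $\Psi^\star_\pi(G)\ge\psi$ and $H(\pi)\le h$, then
\[
\gamma^\star_\pi(G)\gtrsim\psi^2\min\{1,\ h^{-1}\log(h/\psi)\}.
\]
\end{introthm}

\subsection{Notable Examples}

\paragraph{Vertex Expanders.}
Take $\psi=\psi_0$ and $d=n$. The worst-case fastest mixing time has order $(\log n)^2/\log\log n$. If instead $d\le n^{1/\log\log n}$, then it has order $\log d\cdot\log n$. By contrast, the lazy random walk on an edge expander mixes in $O(\log n)$ steps.

\paragraph{Polynomially Small Conductance.}
If $\psi=n^{-\delta}$, then $\kappa\le1/\delta$. Whatever the degrees, Theorem~\ref{thm:A} gives
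\[
\gamma^\star(G)\gtrsim\delta\psi^2
\quad\text{and}\quad
\min_P\tau_P\lesssim\delta^{-1}\psi^{-2}\log n .
\]
For fixed $\delta$ these have exactly the form of the classical bounds for edge conductance. For general graphs, they improve on the earlier bounds by a factor $\log n/\log\log n$.

\subsection{Review of Previous Work}

\subsubsection*{Lower Bounds on the Optimal Gap}

\paragraph{Roch \cite{Roc05}; Olesker-Taylor and Zanetti \cite{OZ24}.}
Roch expressed the optimal gap through Euclidean embeddings of the graph and deduced $\gamma^\star\lesssim\Psi^\star$. The converse in \cite{OZ24} reduces such an embedding to one dimension and then rounds it. We follow the same two steps.

\paragraph{Jain, Pham and Vuong \cite{JPV22}; Kwok, Lau and Tung \cite{KLT22}.}
These papers independently replaced $\log n$ by $\log d$. We use their result for the first term of $\kappa$. The second paper also treats general $\pi$, and shows by example that $\log d$ is necessary for the gap.

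\paragraph{Spalding-Jamieson \cite{Spa25,Spa26}.}
The first paper gives a bound in terms of padded decompositions, which suits special classes such as minor-free graphs. The second is the closest predecessor of Theorem~\ref{thm:C}. It obtains the factor $\log n/\log\log n$ from an optimal average-distortion embedding of Euclidean sets into the line. That embedding is non-expansive on all pairs. We only control edges, which allows a gain from small $\psi$. In both arguments a harmonic sum is compared with an entropy.

\subsubsection*{Lower Bounds on the Fastest Mixing Time}

\paragraph{Ebrahimnejad and Oveis Gharan \cite{EO26}.}
This is the closest predecessor of Theorem~\ref{thm:B}. Using high-dimensional expanders, they refute a conjecture of Steurer on separated sets of vectors. They deduce that there are graphs, with vertex conductance arbitrarily close to $1$, on which every symmetric chain has $\ell_2$ mixing time at least $(\log n)^{5/4-o(1)}$. Our construction is different. It also sharpens their result on separated sets; see \S\ref{sec:steurer}.

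\section{Entropy and the Optimal Spectral Gap}\label{sec:gap}

This section proves Theorem~\ref{thm:C}. Fix $G$, $\pi$ and $\psi\in(0,1]$ with $\Psi^\star_\pi(G)\ge\psi$. We write $\pi(f):=\sum_v\pi(v)f(v)$, and $X,X'$ are independent samples from $\pi$.

\subsection{Preliminaries}

We start from Roch's dual characterisation; see \cite{Roc05}, and \cite{KLT22} for this form. The factor $2$ is due to laziness.

\begin{prop}[Dual Solution]\label{prop:roch}
Let $\lambda:=2\gamma^\star_\pi(G)$. There are $F:V\to\R^V$ and $g:V\to\R_+$ with $\pi(F)=0$, $\pi(\|F\|^2)=1$, $\pi(g)=\lambda$ and
\[
\|F(u)-F(v)\|^2\le g(u)+g(v)\quad\text{for all }\{u,v\}\in E.
\]
\end{prop}

Fix such $F$ and $g$. Vertex conductance enters only through the next lemma, which is a variant of the threshold rounding in \cite{BHT00,KLT22}.

\begin{lem}[Co-Area Inequality]\label{lem:coarea}
Let $f:V\to\R$ and $a:V\to\R_+$ satisfy $|f(u)-f(v)|\le a(u)+a(v)$ for all $\{u,v\}\in E$. If $m$ is a $\pi$-median of $f$, then $\psi\,\pi(|f-m|)\le3\pi(a)$.
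\end{lem}

\begin{proof}
Assume that $m=0$. For $s>0$, the set $S_s:=\{f-a>s\}$ has measure at most $\frac12$. If $v\in\partial S_s$ is adjacent to $u\in S_s$, then $f(v)+a(v)\ge f(u)-a(u)>s$. Hence
\[
\psi\,\pi(S_s)\le\pi\bigl(\{f-a\le s<f+a\}\bigr).
\]
Integrate over $s>0$, do the same for $-f$, and add. This gives $\psi\,\pi\bigl((|f|-a)_+\bigr)\le2\pi(a)$. The claim follows because $\psi\le1$.
\end{proof}

Next we use the function $\|F\|$ to dispose of embeddings which are not well spread. This case distinction is standard; compare \cite{ARV09,Spa26}.

\begin{lem}[Spread]\label{lem:spread}
If $\lambda<\psi^2/72$, then $\E\|F(X)-F(X')\|\ge\frac14$.
\end{lem}

\begin{proof}
Let $m$ be a median of $\|F\|$ and put $r:=(\|F\|-m)_+$. Then $0$ is a median of $r^2$. On an edge $\{u,v\}$,
\[
|r(u)^2-r(v)^2|\le\bigl(r(u)+r(v)\bigr)\|F(u)-F(v)\|
\le\tfrac\psi6\bigl(r(u)^2+r(v)^2\bigr)+\tfrac3\psi\bigl(g(u)+g(v)\bigr).
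\]
Lemma~\ref{lem:coarea} gives $\psi\,\pi(r^2)\le\frac\psi2\pi(r^2)+9\lambda/\psi$, so $\pi(r^2)\le18\lambda/\psi^2<\frac14$. Since $\|F\|\le m+r$, we have $1\le m+\pi(r^2)^{1/2}$, and so $m>\frac12$. Finally, Jensen's inequality and $\pi(F)=0$ give $\E\|F(X)-F(X')\|\ge\E\|F(X)\|\ge m/2$.
\end{proof}

\subsection{Rounding via a Gaussian Channel}

Let $\xi$ be a standard Gaussian vector in $\R^V$, independent of $X$ and $X'$. For $t>0$, define
\[
Y_t:=\sqrt t\,F(X)+\xi
\quad\text{and}\quad
\mmse(t):=\E\bigl\|F(X)-\E(F(X)\mid Y_t)\bigr\|^2 .
\]
Guo, Shamai and Verd\'u \cite{GSV05} proved that the mutual information $I(F(X);Y_t)$ has derivative $\frac12\mmse(t)$ in $t$. This information lies in $[0,H(\pi)]$, so
\begin{equation}\label{eq:immse}
\int_0^\infty\mmse(t)\,dt\le2H(\pi).
\end{equation}
We show that a small gap forces $t\mmse(t)$ to be large over a long range of $t$. The test function is the free energy of the channel, which acts as a smoothed Gaussian projection of $F$.

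\begin{prop}[Rounding at One Scale]\label{prop:scale}
If $\lambda<\psi^2/72$, then for every $t>0$
\[
\frac16\le2\sqrt{\mmse(t)}+\frac6\psi\sqrt{\lambda t\mmse(t)}+\frac{3\lambda\sqrt t}\psi .
\]
\end{prop}

\begin{proof}
For $x,z\in\R^V$, set
\[
\Lambda(x,z):=\frac1{\sqrt t}\log\sum_{v\in V}\pi(v)\exp\Bigl(\sqrt t\,\langle z,F(v)\rangle-\tfrac t2\|x-F(v)\|^2\Bigr).
\]
Let $\mu(x,z)$ be the average of $F(v)$ with weights proportional to these summands. By Bayes' rule, $\mu(x,z)=\E(F(X)\mid Y_t=\sqrt t\,x+z)$. Differentiation gives
\[
\nabla_x\Lambda=\sqrt t\,(\mu-x)\quad\text{and}\quad\nabla_z\Lambda=\mu .
\]
Define the random functions
\[
f(v):=\Lambda(F(v),\xi)\quad\text{and}\quad e(v):=\|\mu(F(v),\xi)-F(v)\|,
\]
so that $\E\,e(X)^2=\mmse(t)$. We estimate $\E|f(X)-f(X')|$ from both sides.

\emph{Upper bound.} The map $x\mapsto\Lambda(x,z)+\frac{\sqrt t}2\|x\|^2$ is convex, being a log-sum-exp of affine functions. It therefore lies above its tangent plane at $F(u)$. For an edge $\{u,v\}$ and any $\theta>0$, this gives
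\begin{align*}
f(u)-f(v)&\le\sqrt t\,e(u)\|F(u)-F(v)\|+\tfrac{\sqrt t}2\|F(u)-F(v)\|^2\\
&\le\tfrac{\sqrt t}2\Bigl(\theta e(u)^2+(1+\theta^{-1})\bigl(g(u)+g(v)\bigr)\Bigr).
\end{align*}
The same holds with $u$ and $v$ exchanged. For each value of $\xi$, Lemma~\ref{lem:coarea} thus applies with $a:=\frac{\sqrt t}2(\theta e^2+(1+\theta^{-1})g)$. Averaging over $\xi$ and then optimising $\theta$, we obtain
\begin{equation}\label{eq:upper}
\E|f(X)-f(X')|\le\frac6\psi\Bigl(\sqrt{\lambda t\mmse(t)}+\tfrac12\lambda\sqrt t\Bigr).
\end{equation}

\emph{Lower bound.} Write $f(v)=\langle\xi,F(v)\rangle+c(v)+R(v)$, where $c(v)$ is deterministic and $\E R(v)=0$. The gradient of $R(v)$ with respect to $\xi$ has norm $e(v)$. The Gaussian Poincar\'e inequality gives $\E R(v)^2\le\E\,e(v)^2$, and hence $\E|R(X)|\le\sqrt{\mmse(t)}$. A centred Gaussian $Z$ of variance $\sigma^2$ satisfies $\E|Z+c|\ge\E|Z|\ge\frac23\sigma$ for every constant $c$. By Lemma~\ref{lem:spread},
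\[
\E|f(X)-f(X')|\ge\tfrac23\E\|F(X)-F(X')\|-2\sqrt{\mmse(t)}\ge\tfrac16-2\sqrt{\mmse(t)}.
\]
Comparison with \eqref{eq:upper} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $K:=\psi^2/\lambda$. If $K<36^4$, then $\gamma^\star_\pi(G)\gtrsim\psi^2$, so assume that $K\ge36^4$. Consider
\[
K\le t\le\bigl(K/(36\psi)\bigr)^2 .
\]
In this range, the last term in Proposition~\ref{prop:scale} is $3\psi\sqrt t/K\le\frac1{12}$. The other two terms sum to at most $8\sqrt{t\mmse(t)/K}$. Thus $\mmse(t)\ge K/(96^2t)$. Integrating over the range and using \eqref{eq:immse},
\[
2h\ge\frac K{96^2}\log\frac K{36^2\psi^2}\ge\frac K{2\cdot96^2}\log\frac K\psi .
\]
Also $K\log(h/K)\le h$. Hence $K\log(h/\psi)=K\log(K/\psi)+K\log(h/K)\lesssim h$, which is the claim.
\end{proof}

\section{From the Spectral Gap to the Mixing Time}

This section proves Theorem~\ref{thm:A}. Inequality \eqref{eq:relax} would give $\log n$ rather than $\log(2\psi n)$. To do better, we mix the optimal chain with a chain on a spanning tree which leaves small sets quickly.

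Norms and inner products on $\R^V$ are unweighted here. For symmetric $P$, write
\[
\cE_P(f):=\langle f,(I-P)f\rangle=\sum_{\{u,v\}\in E}P(u,v)\bigl(f(u)-f(v)\bigr)^2.
\]
We use a theorem of Win \cite{Win89}: if $\Delta\ge3$ is an integer and $G-S$ has at most $(\Delta-2)|S|+2$ components for every $S\subseteq V$, then the connected graph $G$ has a spanning tree of maximum degree at most $\Delta$.

\begin{lem}[A Chain for Small Scales]\label{lem:tree}
Suppose that $\Psi^\star(G)\ge\phi$, where $1/|V|\le\phi\le1$. There is $Q\in\cM(G)$ such that
\[
f(x)^2\le136\,\phi^{-1}\cE_Q(f)+2\phi\|f\|^2\quad\text{for all }f\in\R^V\text{ and }x\in V.
\]
\end{lem}

\begin{proof}
Suppose that $G-S$ has $c\ge2$ components. The smallest $\lfloor c/2\rfloor$ of them contain at most $|V|/2$ vertices in total, and their boundary lies in $S$. So $c\le2|S|/\phi+1$. Win's theorem gives a spanning tree $T$ whose degrees $d_v$ are at most $\lceil2/\phi\rceil+2\le5/\phi$. Define $Q(u,v):=1/(2d_u+2d_v)$ on the edges of $T$, and put the remaining mass on the diagonal. Then $Q\in\cM(G)$.

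Grow a set $S$ from $\{x\}$ as follows. While $|S|<1/\phi$, process a not yet processed vertex of $S$ by adding all its $T$-neighbours to $S$. At the end $1/\phi\le|S|\le6/\phi$, so some $y\in S$ has $f(y)^2\le\phi\|f\|^2$.

Every vertex other than $y$ on the $T$-path from $x$ to $y$ has been processed. The degrees along this path therefore sum to at most $2|S|+5/\phi\le17/\phi$. Hence the sum of $1/Q(u,v)$ over its edges is at most $68/\phi$. Cauchy--Schwarz gives $(f(x)-f(y))^2\le68\,\phi^{-1}\cE_Q(f)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \cite{JPV22,KLT22}, $\gamma^\star(G)\gtrsim\psi^2/\log d$. Together with Theorem~\ref{thm:C} for $h=\log n$, this gives $\gamma^\star(G)\gtrsim\psi^2/\kappa$.

Let $N:=|V|$ and $\phi:=\max\{\psi,1/N\}$. Then $\Psi^\star(G)\ge\phi$ and $\phi N\le\psi n$. Let $P$ be the average of an optimal chain and the chain $Q$ from Lemma~\ref{lem:tree}. Then $\gamma_P\ge\frac12\gamma^\star(G)$ and
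\[
f(x)^2\le272\,\phi^{-1}\langle f,(\phi^2I+I-P)f\rangle\quad\text{for all }f\text{ and }x.
\]
Taking $f=(\phi^2I+I-P)^{-1}\mathbf 1_x$ gives $f(x)\le272/\phi$. In terms of an orthonormal eigenbasis $(\varphi_j)$ of $P$, with eigenvalues $1-\nu_j\in[0,1]$, this reads
\[
\sum_j\frac{\varphi_j(x)^2}{\phi^2+\nu_j}\le\frac{272}\phi .
\]
For $s:=\lceil\phi^{-2}\rceil$ we have $(1-\nu_j)^s\le\phi^2/(\phi^2+\nu_j)$. Thus $P^s(x,x)\le272\phi$ for all $x$. By Cauchy--Schwarz,
\[
|NP^{s+t}(x,y)-1|\le N\max_{v}\sum_{j:\nu_j>0}\varphi_j(v)^2(1-\nu_j)^{s+t}\le272\,\phi Ne^{-\gamma_Pt}.
\]
Therefore $\tau_P\le s+\lceil\gamma_P^{-1}\log(1088\,\psi n)\rceil\lesssim\kappa\,\psi^{-2}\log(2\psi n)$.
\end{proof}

\section{Graphs on Which Every Chain Is Slow}

All chains in this section have uniform equilibrium, and $\pi$ denotes the numerical constant.

\subsection{Set-Up, Main Result and Outline}

The main part of Theorem~\ref{thm:B} is the following construction.

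\begin{thm}[Slow Graphs of Dimension $2k$]\label{thm:slow}
Let $k$ be a power of two, let $0<\psi\le10^{-4}$ and let $q\ge k/\psi$ be an integer. There is a graph $G$ with at most $q^{8k}$ vertices, maximum degree at most $e^{11k}$ and $\Psi^\star(G)\ge\psi$, such that
\[
\tau^\TV_P\gtrsim\psi^{-2}k^2\log q
\quad\text{and}\quad
\gamma_P\lesssim\psi^2/k
\quad\text{for all }P\in\cM(G).
\]
\end{thm}

Let $\HH$ be the hyperbolic plane of curvature $-1$, and $\HH^k$ the Riemannian product of $k$ copies of it. For $z,w\in\HH^k$, write $\rho_i(z,w):=\dist_\HH(z_i,w_i)$. The distance in $\HH^k$ is $\rho:=(\sum_i\rho_i^2)^{1/2}$.

\paragraph{Outline of Proof.} There are three steps.
\begin{enumerate}
\item We take a compact quotient $M$ of $\HH^k$ on which every non-constant eigenfunction oscillates in all $k$ factors. Its Cheeger constant is then $\gtrsim\sqrt k$; see Proposition~\ref{prop:M}.
\item We discretise $M$ at scale $\eps\asymp\psi/\sqrt k$, which suffices for vertex conductance $\psi$; see Lemma~\ref{lem:graph}.
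\item We show that any reversible chain, lifted to $\HH^k$, escapes at speed $O(\eps^2)$ in $\sum_i\rho_i$; see Lemma~\ref{lem:speed}. To mix, it must travel a distance of order $k\log q$.
\end{enumerate}
The idea of passing to a quotient of a product in order to remove its low frequencies is familiar from the work of Khot and Naor \cite{KN06} on cubes and flat tori.

\subsection{Preliminaries: Arithmetic Manifolds}

Let $\KK$ be a totally real number field of degree $k$ and discriminant $d_\KK$. Let $R$ be a non-empty set of finite primes of $\KK$, of even size. The quaternion algebra over $\KK$ ramified exactly at $R$ is a division algebra, and it splits at every real place. Let $\cO$ be a maximal order in it, let $\cO^1$ be the group of elements of $\cO$ of reduced norm one, and put $\Gamma(q):=\cO^1\cap(1+q\cO)$. The real places embed $\cO^1$ as a cocompact lattice in $\mathrm{SL}_2(\R)^k$, so it acts on $\HH^k$ coordinatewise. See \cite{Voi21} for this background. We quote three results.

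\begin{enumerate}
\item[(F1)] \emph{Volume formula} \cite[Chapter~39]{Voi21}. We have
\[
\vol(\cO^1\backslash\HH^k)=2\pi^{-k}d_\KK^{3/2}\zeta_\KK(2)\prod_{\mathfrak p\in R}(\mathrm N\mathfrak p-1).
\]

\item[(F2)] \emph{Selberg's bound in each factor} \cite{JL70,GJ78}. If a non-constant function on $\Gamma(q)\backslash\HH^k$ is a joint eigenfunction of the $k$ coordinate Laplacians, then each of its $k$ eigenvalues is at least $\frac3{16}$.

\item[(F3)] \emph{Dimension-free Buser inequality} \cite{Led04}. A closed connected manifold $M$ with Ricci curvature at least $-1$ satisfies $\lambda_1(M)\le\max\{6\Ch(M),\,36\Ch(M)^2\}$.
\end{enumerate}

Here $\lambda_1(M)$ is the least positive eigenvalue of the Laplacian. The Cheeger constant $\Ch(M)$ is the largest constant such that $\Ch(M)\int|f-m|\le\int|\nabla f|$ for every Lipschitz $f$ with median $m$.

Fact (F2) combines two theorems. By strong approximation and the Jacquet--Langlands correspondence \cite{JL70}, the $k$ eigenvalues are those of the archimedean components of a cuspidal representation of $\mathrm{GL}_2$ over $\KK$; one-dimensional representations contribute only constant functions. The Gelbart--Jacquet bound \cite{GJ78} then applies at each place, whatever $\KK$ and $q$. See \cite{KS09} for discussion and \cite{BB11} for a better constant.

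\begin{prop}[The Manifold]\label{prop:M}
Let $k$ be a power of two and $q\ge5$ an integer. There is a discrete subgroup $\Gamma$ of $\mathrm{SL}_2(\R)^k$ such that $M:=\Gamma\backslash\HH^k$ is a closed manifold and
\begin{enumerate}
\item[(i)] $\sum_i\rho_i(z,\alpha z)\ge4k\log(q/2)$ for all $z\in\HH^k$ and $\alpha\in\Gamma\setminus\{1\}$;
\item[(ii)] $q^k\le\vol M\le(20k^{3/2}q^4)^k$;
\item[(iii)] $\Ch(M)\ge\sqrt k/32$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\KK$ be the maximal real subfield of the $4k$-th cyclotomic field. The latter has degree $2k$ and absolute discriminant $(2k)^{2k}$. So $\KK$ has degree $k$ and $d_\KK\le(2k)^k$. Let $R$ consist of one prime above $2$ and one prime above $3$, and take $\Gamma:=\Gamma(q)$.

(i) Write $\alpha=1+q\beta$ with $\beta\in\cO\setminus\{0\}$. Taking the reduced norm of $\alpha-1$ gives $2-\tr\alpha=q^2\nrd\beta$. The algebra is a division algebra, so $\nrd\beta$ is a non-zero algebraic integer. Its norm to $\mathbb Q$ is thus at least $1$ in absolute value, and
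\[
\prod_{i=1}^k|2-\tr\alpha_i|\ge q^{2k},
\]
where $\alpha_i\in\mathrm{SL}_2(\R)$ is the $i$-th component of $\alpha$. If $\alpha_i$ moves a point of $\HH$ by distance $r$, then it is conjugate to a matrix with singular values $e^{\pm r/2}$. Hence $|2-\tr\alpha_i|\le2+2\cosh(r/2)\le4e^{r/2}$. This proves (i). In particular $\Gamma$ acts freely, so $M$ is a manifold.

(ii) By (i), a product of $k$ open discs of radius $r=2\log(q/2)$ embeds in $M$. Each disc has area $2\pi(\cosh r-1)\ge\pi(q^2/4-2)\ge q$. This is the lower bound. For the upper bound, combine (F1) with
\[
[\cO^1:\Gamma]\le|\cO/q\cO|=q^{4k},\qquad
\zeta_\KK(2)\le(\pi^2/6)^k,\qquad
\prod_{\mathfrak p\in R}\mathrm N\mathfrak p\le6^k .
\]
The result is $\vol M\le2(\pi(2k)^{3/2}q^4)^k\le(20k^{3/2}q^4)^k$.

(iii) The coordinate Laplacians commute and sum to the Laplacian of $M$. So $L^2(M)$ has a basis of joint eigenfunctions, and (F2) gives $\lambda_1(M)\ge3k/16$. The Ricci curvature of $M$ is $-1$. By (F3), $\Ch(M)\ge\min\{k/32,\sqrt{3k}/24\}\ge\sqrt k/32$.
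\end{proof}

\subsection{Construction of the Graph}

Fix $k$, $\psi$ and $q$ as in Theorem~\ref{thm:slow}, and let $M$ be as above. Let $\omega:=\pi^k/k!$ be the volume of the unit ball of $\R^{2k}$. Put
\[
\eps:=128\psi/\sqrt k\le0.0128
\quad\text{and}\quad
b:=\omega\,(\eps/2)^{2k}.
\]
Since $\omega\ge k^{-k}$, we have
\begin{equation}\label{eq:b}
(\psi/k)^{2k}\le b\le\tfrac12 .
\end{equation}
The sectional curvatures of $\HH^k$ lie in $[-1,0]$. By volume comparison, a ball of radius $r$ in $\HH^k$ has volume between $\omega r^{2k}$ and $\omega(\sinh r)^{2k}$.

Take a maximal $\eps$-separated subset of $M$ and its Voronoi partition. Each part lies in a ball of radius $\eps$ and contains an open ball of radius $\eps/2$. The latter is isometric to a ball of $\HH^k$, by Proposition~\ref{prop:M}(i), so each part $A$ has volume at least $b$. Cut $A$ into $\lfloor\vol(A)/b\rfloor$ measurable pieces of equal volume. We obtain a partition $(C_v)_{v\in V}$ of $M$ into \emph{cells} with diameter at most $2\eps$ and volume in $[b,2b]$.

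\begin{defn}[The Graph]\label{def:G}
The graph $G$ has vertex set $V$. Distinct $u,v\in V$ are adjacent if $\dist(C_u,C_v)\le\eps$. Write $N:=|V|$.
\end{defn}

\begin{lem}[Size, Degree and Conductance]\label{lem:graph}
We have $q^k\le N\le q^{8k}$. The maximum degree of $G$ is at most $e^{11k}$, and $\Psi^\star(G)\ge\psi$.
\end{lem}

\begin{proof}
We have $\vol(M)/(2b)\le N\le\vol(M)/b$. The bounds on $N$ follow from Proposition~\ref{prop:M}(ii), \eqref{eq:b} and $q\ge k/\psi\ge10^4$.

The cells of the neighbours of $v$ lie within distance $5\eps$ of any point of $C_v$. As $\sinh(5\eps)\le75\eps$, there are at most $\omega(75\eps)^{2k}/b=150^{2k}\le e^{11k}$ of them.

Let $0<|S|\le N/2$ and $T:=V\setminus(S\cup\partial S)$. If $|T|<|S|/2$, then $|\partial S|>|S|/2$. Suppose that $|T|\ge|S|/2$, and define
\[
f:=\Bigl(1-\eps^{-1}\dist\Bigl(\cdot\,,\bigcup\nolimits_{v\in S}C_v\Bigr)\Bigr)_+ .
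\]
This function is $\eps^{-1}$-Lipschitz. It equals $1$ on the cells of $S$ and $0$ on the cells of $T$, so its gradient vanishes almost everywhere on those cells. Hence $\int|\nabla f|\le2b|\partial S|/\eps$, whereas $\int|f-m|\ge b|S|/2$ for every $m\in\R$. Proposition~\ref{prop:M}(iii) gives $|\partial S|\ge\frac14\eps\Ch(M)|S|\ge\psi|S|$.
\end{proof}

\subsection{The Speed of a Reversible Chain}

We measure displacement in $\HH^k$ by the $\Gamma$-invariant quantity
\[
D(z,w):=\sum_{i=1}^k\log\cosh\rho_i(z,w)\le\tfrac12\rho(z,w)^2 .
\]
This kernel is known to be of negative type \cite{FH74}. We need only the following consequence, which we prove directly.

\begin{lem}[Independent Pairs]\label{lem:neg}
Let $W,W'$ be independent and identically distributed points of $\HH^k$, taking finitely many values. Then $\E D(W,W')\le2\,\E D(z,W)$ for every $z\in\HH^k$.
\end{lem}

\begin{proof}
It suffices to treat $k=1$. For $w\in\HH$, let $a(w)$ be the tangent vector at $z$ which points towards $w$ and has length $\tanh\rho(z,w)$. The hyperbolic law of cosines reads
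\[
\cosh\rho(w,w')=\cosh\rho(z,w)\cosh\rho(z,w')\bigl(1-\langle a(w),a(w')\rangle\bigr).
\]
Take logarithms and expectations, and note that
\[
\E\log\bigl(1-\langle a(W),a(W')\rangle\bigr)\le-\E\langle a(W),a(W')\rangle=-\|\E a(W)\|^2\le0.\qedhere
\]
\end{proof}

For each $v\in V$, fix $z_v\in\HH^k$ projecting into $C_v$. For each edge $\{u,v\}$, fix $\alpha_{uv}=\alpha_{vu}^{-1}\in\Gamma$ with $\rho(z_u,\alpha_{uv}z_v)\le5\eps$. Put $\alpha_{vv}:=1$. A trajectory $x_0,\dots,x_t$ on $G$ has the lifted endpoint
\[
w(x_0,\dots,x_t):=\alpha_{x_0x_1}\cdots\alpha_{x_{t-1}x_t}z_{x_t},
\]
which projects into $C_{x_t}$. The next lemma is an equivariant Markov type inequality, in the spirit of \cite{Bal92,NP08}.

\begin{lem}[Speed]\label{lem:speed}
Let $(X_t)$ be the stationary chain with transition matrix $P\in\cM(G)$, and let $D_t:=D(z_{X_0},w(X_0,\dots,X_t))$. If $t$ is a power of two, then $\E D_t\le\frac{25}2\eps^2t$.
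\end{lem}

\begin{proof}
We have $D_1\le\frac12(5\eps)^2$, so it suffices to prove that $\E D_{2t}\le2\,\E D_t$. Let
\[
W:=w(X_t,X_{t-1},\dots,X_0)\quad\text{and}\quad W':=w(X_t,X_{t+1},\dots,X_{2t}).
\]
The element $\alpha_{X_0X_1}\cdots\alpha_{X_{t-1}X_t}$ sends $W$ to $z_{X_0}$ and $W'$ to $w(X_0,\dots,X_{2t})$. Thus $D_{2t}=D(W,W')$. Given $X_t$, the points $W$ and $W'$ are independent, and by reversibility they have the same law. Lemma~\ref{lem:neg} gives $\E D_{2t}\le2\,\E D(z_{X_t},W')=2\,\E D_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
In view of Lemma~\ref{lem:graph}, only the two bounds on $P$ remain. Let $t$ be the largest power of two not exceeding $k\log q/(200\eps^2)$; the latter is at least $1$. Then $t\asymp\psi^{-2}k^2\log q$.

By Lemma~\ref{lem:speed}, some $x\in V$ has $\E(D_t\mid X_0=x)\le\frac1{16}k\log q$. Define
\[
A:=\bigl\{v\in V: D(z_x,\alpha z_v)\le\tfrac14k\log q\text{ for some }\alpha\in\Gamma\bigr\}.
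\]
Markov's inequality gives $P^t(x,A)\ge\frac34$.

We now bound $|A|$. Cells have diameter at most $2\eps$, and $\log\cosh$ is $1$-Lipschitz. So the cells of $A$ lie in the projection of $\{w:D(z_x,w)\le L\}$, where $L:=\frac14k\log q+2\eps k$. This set has volume at most
\[
e^{2L}\int_{\HH^k}e^{-2D(z_x,w)}\,dw
=e^{2L}\Bigl(2\pi\int_0^\infty\frac{\sinh r}{\cosh^2r}\,dr\Bigr)^k
=\bigl(2\pi e^{4\eps}\sqrt q\bigr)^k\le\bigl(7\sqrt q\bigr)^k .
\]
Since $\vol M\ge q^k$ and $q\ge10^4$, we get $|A|/N\le2(7/\sqrt q)^k\le\frac14$.

Hence $P^t(x,\cdot)$ is at least $\frac12$ from uniform in total variation. This distance is non-increasing in time, so $\tau_P^\TV>t$. Finally, \eqref{eq:relax} and $N\le q^{8k}$ give $t\lesssim\gamma_P^{-1}k\log q$, that is, $\gamma_P\lesssim\psi^2/k$.
\end{proof}

\subsection{Completing the Range of Parameters}

When $\kappa$ is bounded, subdivided expanders suffice.

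\begin{prop}[Subdivided Expanders]\label{prop:sub}
There is a universal $c_1\in(0,2^{-12}]$ with the following property. For all even $m\ge1024$ and integers $\ell\ge2$, there is a graph $G$ with at most $2m\ell$ vertices, maximum degree $3$ and $\Psi^\star(G)\ge c_1/\ell$, such that
\[
\gamma_P\lesssim\ell^{-2}\quad\text{and}\quad\tau_P^\TV\gtrsim\ell^2\log m\quad\text{for all }P\in\cM(G).
\]
\end{prop}

\begin{proof}
For a universal $c_0>0$, there is a cubic graph on $m$ vertices in which at least $c_0\min\{|T|,m-|T|\}$ edges leave each vertex set $T$ \cite{Bol88}. Replace every edge by a path of length $\ell$, which we call a \emph{strand}. The resulting graph $G$ has $N$ vertices, with $m\ell\le N\le2m\ell$.

\emph{Conductance.} Let $0<|S|\le N/2$, and let $T$ be the set of original vertices in $S$. Let $j$ be the number of strands meeting both $S$ and $S^c$. Then $c_0\min\{|T|,m-|T|\}\le j\le3|\partial S|$. Any other strand which meets $S$ has its ends in $T$, and likewise for the complements. Thus
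\[
|S|\le(\ell+1)(j+3|T|)\quad\text{and}\quad|S^c|\le(\ell+1)\bigl(j+3(m-|T|)\bigr).
\]
Since $|S|\le|S^c|$, we get $|S|\le(\ell+1)(1+3/c_0)j\lesssim\ell|\partial S|$.

\emph{Gap.} Let $f$ equal $\min\{i,\ell-i\}$ at the $i$-th vertex of one strand, and zero elsewhere. Then $\cE_P(f)\le\ell$ and $\|f\|^2\gtrsim\ell^3$. Also, $f$ vanishes on at least half of the vertices. Hence $\gamma_P\lesssim\ell^{-2}$.

\emph{Mixing.} Let $A$ be a strand and $r:=\lfloor\frac12\log_2m\rfloor$. Let $B$ be the set of vertices at distance at least $r\ell$ from $A$. Then $|B^c|\le2^{r+2}(\ell+1)\le8\ell\sqrt m\le N/4$.

Carne's formula \cite{Car85} states that $P^t=\E\,T_{|Z_t|}(P)$, where $Z$ is simple random walk on $\mathbb Z$ from $0$ and the $T_j$ are the Chebyshev polynomials. We have $\|T_j(P)\|\le1$, and $\langle\mathbf 1_A,T_j(P)\mathbf 1_B\rangle=0$ for $j<r\ell$. Therefore
\[
\frac1{|A|}\sum_{x\in A}P^t(x,B)\le\sqrt{|B|/|A|}\ \mathbb P(|Z_t|\ge r\ell)\le3\sqrt m\,e^{-r^2\ell^2/(2t)} .
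\]
This is at most $\frac14$ whenever $t\le r^2\ell^2/(2\log m)$. So $\tau^\TV_P\gtrsim\ell^2\log m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $\psi_0:=\min\{10^{-4},c_1/2\}$.

Suppose first that $\kappa\ge16$. Let $k$ be the largest power of two not exceeding $\kappa/16$, and let $q:=\lfloor n^{1/(8k)}\rfloor$. Then $e^{11k}\le d$ and $q^{8k}\le n$. The definition of $\kappa$ gives $k\le\log n$ and $n^{1/(8k)}\ge(\psi^{-1}\log n)^2$, so $q\ge k/\psi$. Theorem~\ref{thm:slow} thus provides a graph in $\cG(n,d,\psi)$. It has the required properties, since $k\asymp\kappa$ and $k\log q\asymp\log n\ge\log(2\psi n)$.

Suppose now that $\kappa<16$. Let $\ell:=\lfloor c_1/\psi\rfloor\ge2$, and let $m$ be the largest even integer with $2m\ell\le n$. Since $n/(2\ell)\ge2^{11}\psi n$ and $\psi n\ge1$, we have $m\ge1024\,\psi n\ge1024$. Proposition~\ref{prop:sub} provides a graph in $\cG(n,d,\psi)$. It has the required properties, since $\ell\asymp1/\psi$, $\log m\ge\log(2\psi n)$ and $\kappa\asymp1$.
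\end{proof}

\subsection{A Consequence for Separated Sets}\label{sec:steurer}

Steurer conjectured that unit vectors with polynomially small average correlation contain two linear-sized subsets at constant distance. The counterexample of \cite{EO26} satisfies the triangle inequality for squared distances, and its linear-sized subsets always come within squared distance $(\log N)^{-1/4+o(1)}$. Its authors suggest that the exponent might be improved to $\frac12$, which would match the structure theorem of \cite{ARV09}. Our graphs achieve this up to a factor $\sqrt{\log\log N}$.

\begin{prop}[Separated Sets]
Let $\beta,\delta\in(0,1)$. For arbitrarily large $N$ there are unit vectors $U_1,\dots,U_N$ with $N^{-2}\sum_{u,v}|\langle U_u,U_v\rangle|\le N^{-1+\delta}$ and the following property. Any two index sets of size at least $\beta N$ contain $u$ and $v$, respectively, with
\[
\|U_u-U_v\|^2\le C_{\beta,\delta}\log\log N/\log N .
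\]
If the bound is replaced by its square root, then the squared distances can also be made to satisfy the triangle inequality.
\end{prop}

\begin{proof}
Take the graph of Definition~\ref{def:G} with $\psi=10^{-4}$, $q=k^{\lceil3/\delta\rceil}$ and $k$ large. By Lemma~\ref{lem:graph}, $k\ge c_\delta\log N/\log\log N$ and $N^\delta\ge k^{3k}$.

For $y\in\HH$, let $\chi_y$ be the multiple of $(1-\dist(y,\cdot))_+$ with unit norm in $L^2(\HH)$. Then $0\le1-\langle\chi_y,\chi_{y'}\rangle\lesssim\dist(y,y')^2$. Let $U_v$ be the tensor product of the $\chi_y$ over the $k$ coordinates $y$ of $z_v$. Its support embeds in $M$ by Proposition~\ref{prop:M}(i), so we regard it as a non-negative unit vector in $L^2(M)$.

If $u$ and $v$ are adjacent, then $\langle U_u,U_v\rangle\ge1-O(\eps^2)$, so $\|U_u-U_v\|^2\lesssim1/k$. Since $\Psi^\star(G)\ge10^{-4}$, any two sets of size at least $\beta N$ are within graph distance $O_\beta(1)$. This gives the distance bound.

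If the supports of $U_u$ and $U_v$ meet, then $C_v$ lies in the projection of the product of the discs of radius $3$ about the coordinates of $z_u$. By \eqref{eq:b}, each $u$ admits at most $(2\pi\cosh3)^k/b\le k^{3k}\le N^\delta$ such $v$. This gives the correlation bound.

For the last claim, replace $U_v$ by the indicator of $\{(y,s)\in M\times\R:0<s<U_v(y)^2\}$. These indicators are unit vectors, and they are orthogonal when the supports of the $U_v$ are disjoint. Their squared distances are $\|U_u^2-U_v^2\|_1\le2\|U_u-U_v\|$, and these satisfy the triangle inequality.
\end{proof}

\section{Open Problems and Concluding Remarks}

Theorems~\ref{thm:A} and~\ref{thm:B} settle, up to universal constants, what the size, degree and vertex conductance of a graph guarantee for reversible chains. We mention three remaining questions.

First, Lemma~\ref{lem:speed} depends on reversibility. Does every vertex expander carry a doubly stochastic chain, not necessarily reversible, which mixes in $O(\log n)$ steps?

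Second, our slow graphs rest on the theory of automorphic forms through (F2). A combinatorial construction with the same parameters would be welcome.

Finally, for non-uniform $\pi$ we have only treated the spectral gap. The sharp mixing time in that setting presumably involves both $H(\pi)$ and $\min_v\pi(v)$, and we leave it open.

\end{document}
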